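\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\inv{inv}
\DeclareMathOperator\Bil{Bil}
\DeclareMathOperator\Alt{Alt}
\DeclareMathOperator\chr{char}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\crs{cr}

\begin{document}

\title[Solvable extensions of global fields]{Solvable extensions of global fields with
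prescribed completions and few ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Grunwald problem asks for a Galois extension of a global field with a given group and
given completions at finitely many places. For solvable groups it was recently settled over
number fields by Demeio, but it has remained open over function fields.

We show that over a global function field every Grunwald problem for a solvable group has a
solution. The construction works over all global fields and bounds the ramification. In
particular, every solvable group $G$ is the Galois group of an extension of $\mQ$ in which
at most $7\log_2|G|$ primes ramify, which extends the bounds known for groups of odd order.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field and $G$ a finite group. A {\it Grunwald problem} for $G$ consists
of a finite set $S$ of places of $K$ and, for each $v\in S$, a Galois extension of $K_v$
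whose group is embedded in $G$. A {\it solution} is a Galois extension of $K$ with group $G$
(a {\it $G$-extension}) which has these completions. Wang's example shows that over a number
field there may be no solution if $S$ contains a prime dividing $|G|$.

Over number fields, all other Grunwald problems are solvable when $G$ is abelian, by the
Grunwald--Wang theorem. The same was proved by Neukirch \cite{Neu} for solvable groups of
order prime to the number of roots of unity in $K$, by Demarche, Lucchini Arteche and Neftin
\cite{DLN} for iterated semidirect products of abelian groups (cf.\ \cite{Har}), and by Harpaz
and Wittenberg \cite{HW} for supersolvable groups. Recently Demeio \cite{Dem} proved it for
all solvable groups. The last two results are obtained by the fibration method in
characteristic $0$.

Over function fields, Shafarevich's theorem provides a $G$-extension for every solvable $G$
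(\cite{SW}), but does not allow its completions to be prescribed. Lucchini Arteche pointed out
in a remark in \cite{LA} that there should be no Brauer--Manin obstruction in this case, at
least for $|G|$ prime to the characteristic, and raised the problem of weak approximation for
the corresponding homogeneous spaces. In terms of Galois extensions the problem is:

\begin{ques}\label{grun.ques}
Does every Grunwald problem over a global function field have a solution?
\end{ques}

To our knowledge this was open even for $2$-groups in odd characteristic.

A second way to refine the inverse Galois problem is to count ramified primes. Boston and
Markin \cite{BM} conjecture that a nontrivial group $G$ can be realized over $\mQ$ with
$\max(1,d)$ ramified places, where $d$ is the rank of the abelianization of $G$. This is known
for semiabelian nilpotent groups (\cite{KNS}), but for most groups one has only upper bounds.
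The method of Scholz and Reichardt realizes a group of odd prime power order $p^m$ with $m$
ramified primes (\cite[Chp.\ 2]{Ser}). This was extended to other global fields by Geyer and
Jarden \cite{GJ} and sharpened by Plans \cite{Pl} and by Markin and Ullom \cite{MU}. Rabayev
\cite{Rab} obtained a bound of order $\log|G|$ for solvable groups of odd order. All of these
bounds rely on the absence of roots of unity. The proofs of Shafarevich and Demeio do not, but
they state no bound.

\begin{ques}\label{ram.ques}
Is every solvable group $G$ a Galois group over $\mQ$ with $O(\log|G|)$ ramified primes?
\end{ques}

We answer Question \ref{grun.ques} for solvable groups, and Question \ref{ram.ques}, in the
affirmative. We allow a Galois action on the group. Let $L/K$ be a finite Galois extension
whose group acts on a finite group $N$. Call a place of $K$ {\it bad} if it ramifies in $L$,
or if $K$ is a number field and the place is archimedean or divides $|N|$. The other places
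are {\it good}. Let $\ell(N)\leq\log_2|N|$ be the length of a chief series of $N$.

\begin{thm}\label{main.thm}
Let $K$ be a global field and assume that $N$ is solvable. Let $S$ be a finite set of good
places, $\xi_v\in H^1(K_v,N)$ for $v\in S$, and $T$ a finite set of places disjoint from $S$.
Then there is a class $\xi\in H^1(K,N)$ such that:
\begin{enumerate}
\item $\xi$ restricts to $\xi_v$ for $v\in S$, and is trivial at $T$ and at the bad places;
\item $\xi$ defines an $N\rtimes\Gal(L/K)$-extension of $K$ containing $L$;
\item at most $|S|+7\ell(N)$ good places outside $S$ ramify in this extension.
\end{enumerate}
\end{thm}

If $K$ is a function field and $L=K$ there are no bad places. Over number fields, (1) and (2)
follow from \cite{Dem} and the new assertion is (3). Elementary abelian groups show that a
bound in terms of $\ell(N)$ cannot be better than linear. The conjecture of Boston and Markin
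itself remains open.

The proof uses neither Shafarevich's theorem nor Demeio's. We lift through one chief factor at
a time, as in \cite{Neu}, and correct each lift by a cocycle with prescribed local behavior.
As in the descent method of \cite{HW} and \cite{Dem}, we require at each stage that no
reciprocity law obstructs the remaining embedding problem. This requirement is a condition on
$3$-cocycles. Its dependence on the correcting cocycle is of degree at most three, however long
the chief series is, and we show that seven new primes suffice to meet it.

Several ideas are taken from earlier work. The invariant of a $3$-cocycle that we use is the
arithmetic Chern--Simons invariant of \cite{CKKPY}; its topological counterpart is used in
\cite{SaW} to study finite quotients of $3$-manifold groups. The use of three primes to make
decomposition groups cyclic goes back to Shafarevich (see \cite{SW}). Prescribing the variation
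of an obstruction in a family of solutions, so that it vanishes for some member of the family,
is a principle of Smith \cite{Smi} which Demeio introduced into this subject.

\section{Embedding problems and local invariants}\label{embedding.sec}

\subsection{Embedding problems}

\subsubsection{Setup}
Fix $K$, $L$ and a solvable $N$ as above. Let $n$ be the largest divisor of $|N|$ which is not
divisible by $\chr K$ (so $n=|N|$ for number fields). Let $\mu$ be the module of roots of
unity of order dividing a power of $n$. We write it additively, and identify its underlying
group with $\mZ[1/n]/\mZ$. Put
$$\Gamma=\Gal(L(\mu)/K),\qquad \Pi=N\rtimes\Gamma .$$
We shall work with groups $H=H_0\rtimes\Gamma$, with $H_0$ finite, which act on $\mu$ through
$\Gamma$. As $\Gamma$ has an open procyclic subgroup, the cohomology groups of $H$ with finite
coefficients are finite, and so are its groups of $1$-cocycles. Cochains are continuous and
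normalized, and inflation is often omitted from the notation. A {\it functional} is a
homomorphism to $\mQ/\mZ$. Recall that functionals can be extended from any subgroup.

The letter $\Sigma$ denotes a nonempty finite set of places which contains the bad places. Let
$\cG_K$ be the absolute Galois group, $\cG_\Sigma$ its maximal quotient unramified outside
$\Sigma$, and $\cG_v\ra\cG_K$ a decomposition group at $v$. A homomorphism from one of these
groups to $H$ is a {\it solution} if it lifts the natural map to $\Gamma$. Thus $H^1(K,N)$ is
the set of solutions $\cG_K\ra\Pi$ up to conjugation by $N$, and similarly for $K_v$.

\subsubsection{The invariant of a $3$-cocycle}
By the Poitou--Tate theorem $H^3(\cG_\Sigma,\mu)$ is the sum of the groups $H^3(K_v,\mu)$ over
the real places (\cite[Chp.\ VIII]{NSW}), and these vanish as $\mu$ is divisible. So every
$z\in Z^3(\cG_\Sigma,\mu)$ is of the form $d\beta$. Given $\beta_v\in C^2(\cG_v,\mu)$ with
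$d\beta_v=z|_{\cG_v}$ for $v\in\Sigma$, put
\begin{equation}\label{I.equ}
I(z;\beta_v)=\sum_{v\in\Sigma}\inv_v(\beta|_{\cG_v}-\beta_v).
\end{equation}
By the reciprocity law this is independent of $\beta$. It does not change if we add to $\Sigma$
a place $v$ with a cochain $\beta_v$ which factors through the unramified quotient of $\cG_v$.
If $z$ vanishes identically on every $\cG_v$, $v\in\Sigma$, we put $J(z)=I(z;0)$.

\begin{defn}
Let $G$ be the quotient of $\Pi$ by a normal subgroup contained in $N$. A {\it $G$-system} on
$\Sigma$ consists of a surjective solution $\phi:\cG_\Sigma\ra G$ and solutions
$\alpha_v:\cG_v\ra\Pi$ which lift $\phi|_{\cG_v}$, for $v\in\Sigma$. Let $\cC(G)$ be the group
of $c\in C^2(\Pi,\mu)$ for which $dc$ is inflated from $G$, and put
$$\Delta_\phi(c)=I(\phi^*dc;\alpha_v^*c),\qquad c\in\cC(G).$$
The system is {\it unobstructed} if $\Delta_\phi=0$.
\end{defn}

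The functional $\Delta_\phi$ kills $C^2(G,\mu)$ and the coboundaries. Hence it factors through
$H^2(C^\bullet(\Pi,\mu)/C^\bullet(G,\mu))$. This group is finite by the Hochschild--Serre
spectral sequence, since $H^j(N_1,\mu)$ is finite for $N_1\leq N$ and $j\geq1$. We may enlarge
$\Sigma$ by any place, choosing an unramified $\alpha_v$ there, without changing $\Delta_\phi$.
Conversely, a good place with unramified $\alpha_v$ may be dropped.

\subsubsection{Extra primes}\label{extra.sec}
An open normal subgroup $U$ of $\Gamma$ which fixes $L$ is also normal in each of our groups
$H$. It is chosen as follows. The proof involves finitely many groups $H$, and finitely many
cochains on them and on finite groups. These are representatives for the elements of certain
finite groups of classes, such as the one above, and cochains which express relations among the
representatives. They depend only on $\Pi$, and not on the primes that we construct. We fix them
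at the outset, and let $\mu_M\subseteq\mu$ contain the values of those with coefficients in
$\mu$. We then take $U$ so small that the cochains on $H$ factor through $H/U$, and that $U$
fixes $\mu_{Mn^2}$. Assertions about all classes in one of these finite groups are checked on
the fixed representatives.

An {\it extra prime} for a solution $\phi:\cG_\Sigma\ra G$ is a place $q\notin\Sigma$ with
$\phi(\cG_q)\subseteq U$. Let $\tau_q,\sigma_q\in\cG_q$ lift a generator of tame inertia and the
Frobenius. We can choose $\tau_q$ so that
\begin{equation}\label{symbol.equ}
\inv_q(h^*f)=f(h\tau_q,h\sigma_q)-f(h\sigma_q,h\tau_q)
\end{equation}
whenever $h$ is a homomorphism from $\cG_q$ to a finite abelian group of exponent dividing $n$,
and $f$ is a bilinear form or one of the fixed $2$-cocycles on this group. For bilinear $f$ this
is the formula for the tame symbol, and as $\mu$ is divisible any $f$ is a bilinear form plus a
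coboundary. In particular $\inv_q(h^*f)=0$ if $h$ has cyclic image. We are free to replace
$\sigma_q$ by $\sigma_q\tau_q^j$.

\subsubsection{Lifts}\label{lifts.sec}
For the rest of this section, $E\ra G$ is an epimorphism over $\Gamma$ whose kernel $A$ is a
finite simple $G$-module of exponent $p\mid n$, and $\phi:\cG_\Sigma\ra G$ is a surjective
solution. Fix $0\neq a\in A$. Let $A'=\Hom(A,\mu)$ be the dual module, which is also simple. Let
$\Bil=\Hom(A,A')$ be the module of bilinear forms $B(x,y)=\langle Bx,y\rangle$, and $\Alt$ the
submodule of alternating forms.

If $\psi$ is a lift of $\phi$ to $E$ and $b$ is a $1$-cocycle with values in $A$, then $b\psi$
is another lift. For an extra prime $q$ we have $\psi(\cG_q)\subseteq A\times U$, and we write
$\psi(\tau_q),\psi(\sigma_q)$ for the components in $A$. A cocycle $b$ is {\it trivial on
$\Sigma$} if it vanishes identically on $\cG_v$ for all $v\in\Sigma$.

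The following device turns equalities of local classes into equalities of local cochains.
Suppose that $\psi$ or $b$ is ramified at a place outside $\Sigma$. As $A$ is simple, it then
maps $\ker(\cG_K\ra\cG_\Sigma)$ onto $A$. Conjugating the embedding $\cG_v\ra\cG_K$ by an element
of this kernel has no effect on anything defined on $\cG_\Sigma$. It allows us to conjugate
$\psi|_{\cG_v}$ by any element of $A$, or to change $b|_{\cG_v}$ by any coboundary. We call this
{\it moving} $\cG_v$. It is always applied with $\Sigma$ enlarged by all primes that are still in
use, so that earlier constructions are unaffected.

\subsection{Cocycles ramified at one prime}
We use Poitou--Tate duality in the following form (\cite[Chp.\ 5]{Nek}). Classes in
$H^i_c(\cG_\Sigma,A)$ are represented by pairs $x=(e,(s_v)_{v\in\Sigma})$, with
$e\in Z^i(\cG_\Sigma,A)$ and $ds_v=e|_{\cG_v}$. Such a pair is trivial if $e=ds$ and all
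$s|_{\cG_v}-s_v$ are coboundaries. The pairing
$$\langle y,x\rangle=I\big(y\cup e;(-1)^{3-i}y\cup s_v\big),\qquad y\in Z^{3-i}(\cG_\Sigma,A'),$$
identifies $H^2_c(\cG_\Sigma,A)$ with the dual of $H^1(\cG_\Sigma,A')$, and maps
$H^1_c(\cG_\Sigma,A)$ onto the dual of $H^2(\cG_\Sigma,A')$.

\begin{lem}\label{cheb.lem}
Let $\cN$ be an open normal subgroup of $\cG_\Sigma$ which acts trivially on $A$ and $A'$. Let
$P$ be a finite group of cochains $\kappa\in C^1(\cG_\Sigma,A')$ with $d\kappa$ inflated from
$\cG_\Sigma/\cN$. Then every functional on $P$ which kills the cochains vanishing on $\cN$ is of
the form $\kappa\mapsto\langle\kappa(\nu),a\rangle$ with $\nu\in\cN$.
\end{lem}

\begin{proof}
Each $\kappa$ restricts to an equivariant homomorphism $\cN\ra A'$, which is zero or surjective.
So the functionals $\langle\kappa(\nu),a\rangle$ form a group whose annihilator consists of the
cochains vanishing on $\cN$.
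\end{proof}

\begin{lem}\label{PT.lem}
Let $x=(e,(s_v))$ represent a class in $H^2_c(\cG_\Sigma,A)$. Let $k$ be an extra prime such that
$e$ vanishes on $\cG_k$ and $\langle\kappa,x\rangle=\langle\kappa(\sigma_k),a\rangle$ for all
$\kappa\in Z^1(\cG_\Sigma,A')$. Then there is $s\in C^1(\cG_{\Sigma\cup\{k\}},A)$ such that
$ds=e$, $s(\tau_k)=a$, and $s|_{\cG_v}-s_v$ is a coboundary for all $v\in\Sigma$.
\end{lem}

\begin{proof}
Extend $x$ to a pair $\tilde x$ on $\Sigma\cup\{k\}$ by the homomorphism $s_k$ with
$s_k(\tau_k)=a$ and $s_k(\sigma_k)=0$. If $\kappa$ is unramified at $k$, then (\ref{symbol.equ})
gives $\langle\kappa,\tilde x\rangle=\langle\kappa,x\rangle-\langle\kappa(\sigma_k),a\rangle=0$.
Hence there is $y\in A$ with $\langle\kappa,\tilde x\rangle=\langle\kappa(\tau_k),y\rangle$ for
all $\kappa\in Z^1(\cG_{\Sigma\cup\{k\}},A')$. If we change $s_k(\sigma_k)$ to $-y$, then
$\tilde x$ pairs to zero with every $\kappa$, and so it is trivial.
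\end{proof}

Let $Q$ be a finite set of extra primes, and let $b,b'\in Z^1(\cG_{\Sigma\cup Q},A)$ be trivial on
$\Sigma$. For $\eta\in Z^2(G,A')$ and $\lambda\in Z^1(G,\Bil)$, the cocycles $\eta\cup b$ and
$\lambda\cup b\cup b'$ vanish on $\cG_v$ for all $v\in\Sigma\cup Q$. By (\ref{I.equ}) and
(\ref{symbol.equ}), $J(\eta\cup b)$ depends only on the class of $\eta$, and for $B\in\Bil$ we have
\begin{equation}\label{link.equ}
J(dB\cup b\cup b')=\sum_{q\in Q}\big(B(b(\tau_q),b'(\sigma_q))-B(b(\sigma_q),b'(\tau_q))\big).
\end{equation}
The next proposition says that this is the only relation that a new cocycle has to satisfy.

\begin{prop}\label{one.prop}
Let $b_1,\ldots,b_r\in Z^1(\cG_{\Sigma\cup Q},A)$, $r\geq0$, be trivial on $\Sigma$, and assume
that each is ramified at a prime where the others are not. Let $t_q\in A$ for $q\in Q$, and
$u_1,\ldots,u_r\in A$. Let $f$ be a functional on $H^2(G,A')$, and let $R_1,\ldots,R_r$ be
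functionals on $Z^1(G,\Bil)$ with
\begin{equation}\label{R.equ}
R_i(dB)=\sum_{q\in Q}B(b_i(\tau_q),t_q)-B(u_i,a)\qquad\text{for all }B\in\Bil.
\end{equation}
Then there is an extra prime $k\notin Q$ with $b_i(\sigma_k)=u_i$ for all $i$, and, after moving,
a cocycle $b\in Z^1(\cG_{\Sigma\cup Q\cup\{k\}},A)$ which is trivial on $\Sigma$ and satisfies
$$b(\tau_k)=a,\qquad b(\tau_q)=0,\quad b(\sigma_q)=t_q\quad(q\in Q),$$
$$J(\eta\cup b)=f(\eta),\qquad J(\lambda\cup b_i\cup b)=R_i(\lambda)\qquad
\text{for all }\eta,\lambda,i.$$
\end{prop}

\begin{proof}
The map $\Phi=(b_1,\ldots,b_r,\phi):\cG_{\Sigma\cup Q}\ra H=A^r\rtimes G$ is onto, by the
assumption on ramification and the simplicity of $A$. Let $\iota_i:H\ra A$ be the coordinate
cocycles. Choose a complement $Z_0$ to the coboundaries in $Z^2(G,A')$, and put
$$Z=Z_0\oplus\bigoplus_i\big(Z^1(G,\Bil)\cup\iota_i\big)\subseteq Z^2(H,A').$$
Let $F$ be the functional on $Z$ with components $f,R_1,\ldots,R_r$. We regard $Z$ as a group of
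cocycles on $\cG_{\Sigma\cup Q}$. Let $P$ be the finite group of
$\kappa\in C^1(\cG_{\Sigma\cup Q},A')$ with $d\kappa\in Z$. Choose $\tilde u$ with
$\Phi(\tilde u)=(u_1,\ldots,u_r)\in A^r$.

We claim that the functional
\begin{equation}\label{kappa.equ}
\kappa\mapsto\sum_{q\in Q}\langle\kappa(\tau_q),t_q\rangle-\langle\kappa(\tilde u),a\rangle-F(d\kappa)
\end{equation}
kills every $\kappa\in P$ which is inflated from $H$. Write
$d\kappa=\eta+\sum\lambda_i\cup\iota_i$. Restriction to $G$ shows that $\eta=0$ and that
$\kappa_0=\kappa|_G$ is a cocycle. The cochain $\kappa'=\kappa-\kappa_0$ vanishes on $G$, and
satisfies $\kappa'(xh)=\kappa'(x)+\kappa'(h)$ for $x\in A^r$, $h\in H$. Hence
$\kappa'=\sum B_i\cup\iota_i$ with $B_i\in\Bil$, and $\lambda_i=dB_i$. Since $\kappa_0$ vanishes
at $\tau_q$ and $\tilde u$, the claim follows from (\ref{R.equ}).

By Lemma \ref{cheb.lem}, the functional (\ref{kappa.equ}) equals $\langle\kappa(\nu),a\rangle$ for
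some $\nu\in\Phi^{-1}(U)$. By Chebotarev's theorem there is a prime $k$ with $\sigma_k$ as close to
$\nu\tilde u$ as we wish. Then $k$ is an extra prime, $b_i(\sigma_k)=u_i$, and
\begin{equation}\label{F.equ}
F(d\kappa)=\sum_{q\in Q}\langle\kappa(\tau_q),t_q\rangle-\langle\kappa(\sigma_k),a\rangle
\qquad\text{for all }\kappa\in P.
\end{equation}
Apply Lemma \ref{PT.lem} on $\Sigma\cup Q$, with $e=0$, with $s_v=0$ for $v\in\Sigma$, and with
$s_q$ the unramified homomorphism $\sigma_q\mapsto t_q$. Its hypothesis is the case $d\kappa=0$ of
(\ref{F.equ}). We obtain a cocycle $b$ with the required values at $Q$ and at $\tau_k$, and
elements $a_v\in A$ with $b|_{\cG_v}=da_v$ for $v\in\Sigma$.

For $\eta\in Z$ let $F'(\eta)=I(\eta\cup b;\beta_v)$, where $\beta_v=\eta\cup a_v$ for
$v\in\Sigma$ and $\beta_v=0$ at the extra primes. If $\eta=d\kappa$ with $\kappa\in P$, we can
compute $F'(\eta)$ with $\beta=\kappa\cup b$. The places of $\Sigma$ contribute zero, so
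(\ref{symbol.equ}) and (\ref{F.equ}) give $F'(\eta)=F(\eta)$. Thus $F-F'$ is induced by a
functional on $H^2(\cG_{\Sigma\cup Q},A')$, and hence by a class in $H^1_c(\cG_{\Sigma\cup Q},A)$.
Add a representative of this class to $(b,(a_v))$. This does not change $b$ on $\cG_q$ or at
$\tau_k$. Since every $\eta\in Z$ vanishes on the decomposition groups of the extra primes, we now
have $F'=F$.

Finally, move $\cG_v$ by an element $\nu_v\in\ker(\cG_K\ra\cG_{\Sigma\cup Q})$ with
$b(\nu_v)=a_v$. Then $b$ becomes trivial on $\Sigma$. Let $d\beta=\eta\cup b$, and write
$g'=\nu_vg\nu_v^{-1}$. Up to a coboundary, $\beta(g,h)-\beta(g',h')$ equals
$$d\beta(\nu_v,g,h)-d\beta(g',\nu_v,h)+d\beta(g',h',\nu_v)=(\eta\cup a_v)(g,h).$$
So after the move $J(\eta\cup b)=F'(\eta)=F(\eta)$ for all $\eta\in Z$.
\end{proof}

\subsection{Cocycles of degree three on $E$}\label{W.sec}
Let $W=W(E)$ be the group of cocycles in $Z^3(E,\mu)$ which vanish on $A$, modulo those inflated
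from $G$ and modulo the coboundaries of $2$-cochains which vanish on $A$. If $c\in C^2(E,\mu)$ and
$c|_A$ is a cocycle, then $dc$ defines an element of $W$, and we put
$\omega_c(x,y)=c(x,y)-c(y,x)$ for $x,y\in A$. As $H^2(A,\mu)=\Alt$, the forms $\omega_c$ are exactly
the alternating forms.

Fix a lift $\psi:\cG_{\Sigma\cup Q}\ra E$, where $Q$ is a finite set of extra primes. For a cocycle
$b$ on $\cG_{\Sigma\cup Q}$ which is trivial on $\Sigma$, put
$$\rho_b(z)=J\big((b\psi)^*z-\psi^*z\big).$$
By (\ref{I.equ}) and (\ref{symbol.equ}),
\begin{equation}\label{rho.equ}
\rho_b(dc)=\sum_{q\in Q}\big(\omega_c(b\psi(\tau_q),b\psi(\sigma_q))
-\omega_c(\psi(\tau_q),\psi(\sigma_q))\big).
\end{equation}
In particular $\rho_b$ is a functional on $W$.

\begin{lem}\label{W.lem}
The group $W$ is finite, and there is a homomorphism $\lambda:W\ra Z^1(G,\Alt)$ with the following
properties.
\begin{enumerate}
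\item[\rm(a)] $\lambda(dc)=d\omega_c$.
\item[\rm(b)] There are a group $Y$ of cocycles which maps onto $\ker\lambda$, and a homomorphism
$Y\ra H^2(G,A')$, $z\mapsto\eta_z$, whose kernel maps to zero in $W$, such that
$\rho_b(z)=J(\eta_z\cup b)$ for all $z\in Y$ and all $b$.
\item[\rm(c)] $\rho_{b+b'}(z)=\rho_b(z)+\rho_{b'}(z)+J(\lambda(z)\cup b\cup b')$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F^i$ be the complex of cochains on $E$ which depend on their first $i$ arguments only through
their images in $G$. The cochains in $F^1$ vanish on $A$. By \cite[Chp.\ II]{HS}, with the order of
the arguments reversed, restricting the last $j$ arguments to $A$ gives isomorphisms
\begin{equation}\label{E1.equ}
H^{i+j}(F^i/F^{i+1})\cong C^i(G,H^j(A,\mu)),
\end{equation}
under which the first differential is the coboundary. We call the image of a cochain under
(\ref{E1.equ}) its {\it symbol}.

Let $z$ be a $3$-cocycle which vanishes on $A$. By (\ref{E1.equ}) for $i=0$, we can write
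$z=z'+dc$ with $z'\in F^1$, and then $c|_A$ is a cocycle. For the same reason there is $c'$ with
$dc'\in F^1$ and $c'|_A=c|_A$. So $z$ is equivalent in $W$ to $z'+dc'\in F^1$. For a cocycle
$z\in F^1$, let $\lambda(z)\in Z^1(G,\Alt)$ be its symbol:
$$\lambda(z)(g)(gx,gy)=z(g,x,y)-z(g,y,x).$$
It vanishes on inflated cocycles, and $\lambda(dc)=d\omega_c$ when $dc\in F^1$. So $\lambda$ is well
defined on $W$, and (a) holds.

If $\lambda(z)=0$ then $z\in F^2+dF^1$. Let $Y$ be the group of $3$-cocycles in $F^2$, and for
$z\in Y$ let $\eta_z$ be the class of its symbol $\eta$. If $\eta_z=0$ then $z\in F^3+dF^1$, so $z$
is zero in $W$. It follows that $W$ is finite. The cocycle identity gives
$z(g,h,xh')=z(g,h,x)+z(g,h,h')$ for $z\in Y$ and $x\in A$. That is,
$(b\psi)^*z-\psi^*z=\eta\cup b$, which proves (b).

For (c), let $z\in F^1$. Let $H=(A\times A)\rtimes E$, with coordinate cocycles $\iota_1,\iota_2$,
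and let $m:H\ra E$ be the multiplication. Filter the cochains on $H$ with respect to the kernel
$V=A^3$ of $H\ra G$. Let $P_1,P_2$ be the endomorphisms of $H$ which kill the first and the second
factor $A$. Then $\pi=(1-P_1^*)(1-P_2^*)$ is an idempotent endomorphism of the filtered complex. It
kills $H^0(V,\mu)$ and $H^1(V,\mu)$, so by (\ref{E1.equ}) we have $H^3(\pi F^2)=0$. The cocycles
$\pi m^*z$ and $\lambda(z)\cup\iota_1\cup\iota_2$ lie in $\pi F^1$. They have the same symbol, since
an alternating form in $\pi H^2(V,\mu)$ is determined by its values on the pairs $(x,0,0),(0,y,0)$.
Therefore
$$\pi m^*z=\lambda(z)\cup\iota_1\cup\iota_2+d\gamma,\qquad\gamma\in\pi F^1.$$
The cochain $\gamma$ vanishes on $V$ and on the image of each $P_i$. So its pullback by
$(b,b',\psi)$ vanishes on $\cG_v$ for all $v\in\Sigma\cup Q$. Pulling back the last identity and
applying $J$ gives (c).
\end{proof}

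Let $\cT=H^3(A,\mu)^G$. For $t\in\cT$ put
$\crs(t)=(\pr_1+\pr_2)^*t-\pr_1^*t-\pr_2^*t\in H^3(A\times A,\mu)$.

\begin{lem}\label{cross.lem}
If $|A|>2$ then $\crs$ is injective on $\cT$.
\end{lem}

\begin{proof}
If $\crs(t)=0$ then $(f+g)^*t=f^*t+g^*t$ for any two homomorphisms $f,g$ into $A$. For $x\in A$,
let $t_x\in H^3(\mZ/p,\mu)$ be the pullback of $t$ along $1\mapsto x$. Then $t_x$ is additive in
$x$. The identity of $A$ is a sum of maps which factor through $\mZ/p$, so it suffices to show that
all $t_x$ vanish. Since $-1$ acts trivially on $H^3(\mZ/p,\mu)$, we have $t_x=t_{-x}=-t_x$. This
settles odd $p$. For $p=2$, the map $x\mapsto t_x$ is a $G$-invariant homomorphism to $\mZ/2$, and
it vanishes because $A$ is simple and $|A|>2$.
\end{proof}

\section{Solvable extensions with prescribed completions}

\subsection{Proof of Theorem \ref{main.thm}}
Let $\cB$ be the kernel of the restriction $H^2(\Pi,\mu)\ra H^2(\Gamma,\mu)$. It is finite, being
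isomorphic to $H^2(C^\bullet(\Pi,\mu)/C^\bullet(\Gamma,\mu))$. A local solution
$\alpha_v:\cG_v\ra\Pi$ defines a functional on $\cB$ by
$$[\alpha_v](c)=\inv_v(\alpha_v^*c).$$
It is zero for the trivial solution $\cG_v\ra\Gamma\subseteq\Pi$. We deduce Theorem \ref{main.thm}
from the following theorem, which is proved in Section \ref{proof.sec}.

\begin{thm}\label{key.thm}
Let $\alpha_v:\cG_v\ra\Pi$, $v\in\Sigma$, be solutions with $\sum_{v\in\Sigma}[\alpha_v]=0$. Then
there is a surjective solution $\cG_K\ra\Pi$ whose restriction to $\cG_v$ is $N$-conjugate to
$\alpha_v$ for all $v\in\Sigma$, and which is ramified at no more than $7\ell(N)$ places outside
$\Sigma$. If $\chr K$ does not divide $|N|$, then these places have cyclic decomposition groups in
$N\rtimes\Gal(L/K)$.
\end{thm}

At good places the hypothesis can always be arranged:

\begin{lem}\label{mirror.lem}
Let $\alpha_v$ be a solution at a good place $v$. Then there are infinitely many good places $w$
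which have a solution $\alpha_w$ with $[\alpha_w]=-[\alpha_v]$.
\end{lem}

\begin{proof}
Let $T_v$ be the tame quotient of $\cG_v$, and $p_v$ the residue characteristic. The map
$\cG_v\ra T_v$ has a pro-$p_v$ kernel and $T_v$ has cohomological $p_v$-dimension $1$, so the map
has a section. The resulting endomorphism of $\cG_v$ commutes with the map to $\Gamma$, and acts
trivially on $H^2(\cG_v,\mu)=H^2(T_v,\mu)$. We may therefore assume that $\alpha_v$ is tame.

The group $T_v$ has generators $\sigma,\tau$ and the relation $\sigma\tau\sigma^{-1}=\tau^{\|v\|}$,
where $\|v\|$ is the order of the residue field. Write $\alpha_v(\tau)=x$ and
$\alpha_v(\sigma)=y\gamma_v$, with $x,y\in N$ and $\gamma_v\in\Gamma$. Then $x^n=1$. By Chebotarev's
theorem there are infinitely many good $w$ with Frobenius $\gamma_w\in\gamma_vU$. They satisfy
$\|w\|\equiv\|v\|$ (mod $Mn$). So for any choice of such generators $\sigma',\tau'$ of $T_w$, the
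assignment $\tau'\mapsto x$, $\sigma'\mapsto y\gamma_w$ defines a solution $\alpha_w$.

A representative of $c\in\cB$ defines an extension of $\Pi/U$ by $\mu_M$. Let $\tilde x,\tilde y$ be
lifts of $x,y\gamma_v$ to this extension, and put
$r(c)=\tilde y\tilde x\tilde y^{-1}\tilde x^{-\|v\|}\in\mu_M$. We get the same element from $w$.
Evaluating the defining relation in this way is an injective map $H^2(T_v,\mu_M)\ra\mu_M$, hence an
isomorphism, and so is $\inv_v$. Thus $[\alpha_v]=\epsilon_vr$ and $[\alpha_w]=\epsilon_wr$, with
units $\epsilon_v,\epsilon_w$ of $\mZ/M$ that depend only on the generators. Replacing $\tau'$ by
another generator ${\tau'}^j$ divides $\epsilon_w$ by $j$. So we can arrange that
$\epsilon_w=-\epsilon_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
For $v\in S$ let $\alpha_v$ represent $\xi_v$, and choose $w$ and $\alpha_w$ as in Lemma
\ref{mirror.lem}, with the places $w$ distinct and outside $S\cup T$. Let $\Sigma$ consist of $S$,
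these $|S|$ places, $T$ and the bad places; we enlarge $T$ if this set is empty. At $T$ and at the
bad places take the trivial solution. Then $\sum_{v\in\Sigma}[\alpha_v]=0$, and the solution given
by Theorem \ref{key.thm} defines the required class $\xi$.
\end{proof}

\subsection{Consequences}
Taking $L=K$, we obtain the answers to Questions \ref{grun.ques} and \ref{ram.ques}.

\begin{cor}
Let $K$ be a global function field and $G$ a finite solvable group, whose order may be divisible by
$\chr K$. Then every Grunwald problem for $G$ at a finite set $S$ has a solution in which at most
$2|S|+7\ell(G)$ places ramify. \qed
\end{cor}

\begin{cor}
Let $K$ be a global field, $G$ a finite solvable group and $T$ a finite set of places. Then $K$ has
a $G$-extension in which $T$ splits completely and at most $7\ell(G)\leq7\log_2|G|$ places ramify.
If $\chr K$ does not divide $|G|$, it can be chosen to be tamely ramified with cyclic decomposition
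groups.
\end{cor}

\begin{proof}
Apply Theorem \ref{key.thm} with trivial solutions at $T$ and at the bad places.
\end{proof}

When nontrivial conditions are imposed at bad places, the reciprocity law is the only obstruction.
For number fields this is a form of Demeio's theorem.

\begin{cor}
Let $\cB_\Sigma$ be the group of $c\in\cB$ which are killed by $[\alpha_w]$ for all $w\notin\Sigma$
and all solutions $\alpha_w$. A family of solutions $(\alpha_v)_{v\in\Sigma}$ comes from
$H^1(K,N)$ if and only if $\sum_{v\in\Sigma}[\alpha_v]$ vanishes on $\cB_\Sigma$.
\end{cor}

\begin{proof}
Necessity follows from reciprocity. Conversely, as $\cB$ is finite, the condition implies that
$-\sum_{v\in\Sigma}[\alpha_v]$ is a sum of functionals $[\alpha_w]$ with $w\notin\Sigma$. By two
applications of Lemma \ref{mirror.lem}, each of these occurs at infinitely many places, so we may
take the places $w$ to be distinct. Add them to $\Sigma$ and apply Theorem \ref{key.thm}.
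\end{proof}

\section{Proof of Theorem \ref{key.thm}}\label{proof.sec}

The theorem follows by induction from the next proposition. We prove the proposition in Section
\ref{char.sec} for kernels of order a power of the characteristic, and in Sections \ref{three.sec}
and \ref{seven.sec} for all other kernels.

\begin{prop}\label{step.prop}
Let $N_2\subset N_1\subseteq N$ be normal subgroups of $\Pi$ such that $A=N_1/N_2$ is a chief factor
of $\Pi$. Put $G=\Pi/N_1$ and $E=\Pi/N_2$, and let $(\phi,(\alpha_v))$ be an unobstructed $G$-system
on $\Sigma$. Then there is a set $Q$ of at most $7$ extra primes and, after moving, an unobstructed
$E$-system on $\Sigma\cup Q$ which lifts $\phi$ and has the same $\alpha_v$ for $v\in\Sigma$. If
$\chr K$ does not divide $|A|$, then the image of $\alpha_q$ in $\Pi/U$ is cyclic for all $q\in Q$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{key.thm}]
The natural map $\phi:\cG_\Sigma\ra\Gamma$ and the $\alpha_v$ form a $\Gamma$-system. To compute
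$\Delta_\phi(c)$ for $c\in\cC(\Gamma)$, we may subtract the inflation of $c|_\Gamma$ and assume that
$c|_\Gamma=0$. Then $dc=0$ and $\Delta_\phi(c)=-\sum_v[\alpha_v](c)=0$. So the system is
unobstructed. Apply Proposition \ref{step.prop} successively along a maximal chain of normal
subgroups of $\Pi$ contained in $N$. This chain has at most $\ell(N)$ steps, and we end with a
$\Pi$-system. The elements by which we moved $\cG_v$ are trivial in $\Gamma$, so moving changes the
restriction of the final solution only by conjugation in $N$.
\end{proof}

Throughout, $\psi_v:\cG_v\ra E$ denotes the image of $\alpha_v$.

\subsection{Kernels of order a power of the characteristic}\label{char.sec}

\begin{proof}[Proof of Proposition \ref{step.prop} when $A$ is a $p$-group, $p=\chr K$]
Choose two extra primes $q,q'$. A $p$-torsion sheaf on an affine curve of characteristic $p$ has no
cohomology in degree $2$ (\cite[X, 5.1]{SGA}). Hence $H^2(\cG_\Sigma,A)=0$, and the map
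$$H^1(\cG_{\Sigma\cup\{q,q'\}},A)\ra\bigoplus_{v\in\Sigma\cup\{q'\}}H^1(K_v,A)$$
is onto, as one sees from the extension by zero of $A$ to the complement of $q$
(cf.\ \cite[Chp.\ IX, \S2]{NSW}). So $\phi$ has a lift $\psi:\cG_{\Sigma\cup\{q,q'\}}\ra E$ which is
ramified at $q'$ and is $A$-conjugate to $\psi_v$ on $\cG_v$, for $v\in\Sigma$. It is surjective as
$A$ is simple. After moving as in Section \ref{lifts.sec}, we have $\psi|_{\cG_v}=\psi_v$.

Let $N_p$ be a $p$-Sylow subgroup of $N_1$. The maximal pro-$p$ quotients of $\cG_q$ and $\cG_{q'}$
are free, so the restrictions of $\psi$ lift to solutions $\alpha_q,\alpha_{q'}$ with values in
$N_p\times U$. Since $\mu$ has no $p$-torsion, $H^3(G,\mu)=H^3(E,\mu)$, and hence
$\cC(E)=\cC(G)+C^2(E,\mu)$. Every $c\in\cC(G)$ restricts to a cocycle on $N_p$, hence to a
coboundary. So $q$ and $q'$ contribute nothing, and $\Delta_\psi(c)=\Delta_\phi(c)=0$.
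\end{proof}

\subsection{Correcting a lift at three primes}\label{three.sec}
In this section $E\ra G$ is any epimorphism as in Section \ref{lifts.sec}; the group $E$ need not be
a quotient of $\Pi$.

\begin{prop}\label{three.prop}
Let $Q_0$ be a finite set of extra primes and $\psi:\cG_{\Sigma\cup Q_0}\ra E$ a lift of $\phi$. Let
$\delta$ be a functional on $W$ such that
\begin{equation}\label{delta.equ}
\delta(dc)=\sum_{q\in Q_0}\omega_c(\psi(\tau_q),\psi(\sigma_q))
\end{equation}
whenever $c|_A$ is a cocycle. Then there is a set $Q_1$ of three further extra primes and, after
moving, a cocycle $b$ which is trivial on $\Sigma$ and unramified outside $Q_1$, such that:
\begin{enumerate}
\item $\delta+\rho_b=0$;
\item $b(\tau_q)=a$ for $q\in Q_1$, and $b\psi(\sigma_q)=0$ for $q\in Q_0\cup Q_1$, with a suitable
choice of the $\sigma_q$.
\end{enumerate}
\end{prop}

\begin{proof}
Whenever we apply Proposition \ref{one.prop}, $Q$ is the set of all extra primes used so far, and
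$t_q=0$ unless stated otherwise. Put
$$\Lambda=\lambda(W),\qquad\cP=\{B\in\Bil\mid dB\in\Lambda\}.$$
By Lemma \ref{W.lem}(a), $\cP$ contains $\Alt$.

Call a cocycle $b$ {\it neutral} if it is trivial on $\Sigma\cup Q_0$, is ramified only at extra
primes $q$ with $b(\tau_q)=a$, and satisfies $J(\eta\cup b)=0$ for all $\eta\in H^2(G,A')$. By Lemma
\ref{W.lem}(b), $\rho_b$ is then a functional on $\Lambda$. For $B\in\cP$ put
$$\theta_b(B)=\rho_b(dB)-\sum_qB(a,b\psi(\sigma_q)),$$
where $q$ runs over the primes at which $b$ is ramified. By (\ref{rho.equ}), $\theta_b$ is a
functional on $\cP/\Alt$.

\smallskip
{\it Step 1. Every functional on $\cP/\Alt$ equals $\theta_b$ for a neutral $b$ which is ramified at
two new primes.}

For $B\in\cP$ the quadratic form $B(x,x)$ is $G$-equivariant, because $dB$ takes alternating values.
If this form vanishes at $a$ and its polar form vanishes on $\{a\}\times A$, then it is zero, since
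$a$ generates $A$. Consequently every functional on $\cP/\Alt$ is of the form
\begin{equation}\label{quad.equ}
B\mapsto jB(a,a)+B(a,u)+B(u,a),\qquad j\in\mZ,\ u\in A.
\end{equation}

For each functional $w$ on $\cP/\Alt$, Proposition \ref{one.prop} with $r=0$ and $f=0$ gives a
neutral $b_w$ which is ramified at a single new prime $q_w$. Replacing $\sigma_{q_w}$ by
$\sigma_{q_w}\tau_{q_w}^j$ changes $\theta_{b_w}(B)$ by $-jB(a,a)$. So by (\ref{quad.equ}) we may
assume that
$$\theta_{b_w}(B)=w(B)+B(a,u_w)+B(u_w,a)$$
for some $u_w\in A$. An invariant form $B$ is determined by $B(a,\cdot)$. Hence there is $t_w\in A$
with $B(a,t_w)=B(u_w,a)$ for all $B\in\Bil^G$. It follows that
$R_w(dB)=B(a,t_w)-B(u_w,a)$ is well defined, and we extend it to $Z^1(G,\Bil)$.

Apply Proposition \ref{one.prop} to the family $(b_w)$, with $u_w$, $R_w$, $t_{q_w}=t_w$ and $f=0$.
We obtain a neutral $b$ which is ramified at one new prime $k$. By Lemma \ref{W.lem}(c) and
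(\ref{link.equ}),
\begin{align*}
\theta_{b_w+b}(B)&=\theta_{b_w}(B)+\theta_b(B)+\big(B(a,t_w)-B(u_w,a)\big)\\
&\qquad-\big(B(a,t_w)+B(a,u_w)\big)\\
&=w(B)+\theta_b(B).
\end{align*}
We do not know $\theta_b$, but as $w$ varies $w+\theta_b$ runs over all functionals. This completes
Step 1.

\smallskip
{\it Step 2. Preparing for every outcome of the last prime.}

Let $X$ be the finite set of pairs $i=(\rho,y)$, where $\rho$ is a functional on $\Lambda$, $y\in A$,
and $\rho(d\omega)=\omega(a,y)$ for all $\omega\in\Alt$. For such a pair,
$B\mapsto-\rho(dB)-B(y,a)$ is a functional on $\cP/\Alt$. By Step 1 there are neutral cocycles $b_i$,
$i\in X$, ramified at disjoint sets $Q_i$ of two primes each, with
\begin{equation}\label{theta.equ}
\theta_{b_i}(B)=-\rho(dB)-B(y,a)\qquad\text{for all }B\in\cP.
\end{equation}
Put $u_i=-y$, and
$$t_q=-b_i\psi(\sigma_q)\ \text{ for }q\in Q_i,\qquad t_q=-\psi(\sigma_q)\ \text{ for }q\in Q_0.$$
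Equation (\ref{theta.equ}) says that
$$-(\rho+\rho_{b_i})(dB)=\sum_{q\in Q_i}B(a,t_q)-B(u_i,a)\qquad\text{for all }B\in\cP.$$
Since $\cP$ is the full preimage of $\Lambda$ under $d$, there is a functional $R_i$ on
$Z^1(G,\Bil)$ which satisfies (\ref{R.equ}) and restricts to $-\rho-\rho_{b_i}$ on $\Lambda$. By
Lemma \ref{W.lem}(b), there is a functional $f$ on $H^2(G,A')$ with $f(\eta_z)=-\delta(z)$ for all
$z\in Y$.

\smallskip
{\it Step 3. The last prime.}

Apply Proposition \ref{one.prop} to these data, and let $k$ and $b'$ be the resulting prime and
cocycle. By the choice of $f$, the functional $\delta+\rho_{b'}$ kills $\ker\lambda$, and so defines
a functional $\rho$ on $\Lambda$. Put $y=b'\psi(\sigma_k)$. The lift $b'\psi$ kills $\sigma_q$ for
$q\in Q_0$, and is unramified at all other extra primes except $k$. So (\ref{rho.equ}) and
(\ref{delta.equ}) give $\rho(d\omega)=\omega(a,y)$ for $\omega\in\Alt$. That is, $i=(\rho,y)$ belongs
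to $X$.

Take $b=b_i+b'$ and $Q_1=Q_i\cup\{k\}$. By Lemma \ref{W.lem}(c),
$$\delta+\rho_b=(\rho+\rho_{b_i}+R_i)\circ\lambda=0.$$
We have $b\psi(\sigma_k)=y+u_i=0$, and $b\psi(\sigma_q)=0$ for $q\in Q_0\cup Q_i$ by the choice of
$t_q$. Finally, $b$ is unramified at the remaining primes used in the construction.
\end{proof}

\subsection{Kernels of order prime to the characteristic}\label{seven.sec}
We return to the notation of Proposition \ref{step.prop}, with $A$ of exponent $p\mid n$. For
$c\in\cC(E)$, let $t(c)\in\cT$ be the class of $dc|_A$. Fix a lift $\tilde a\in N_1$ of $a$ of
$p$-power order. If $q$ is an extra prime at which a lift of $\phi$ sends $\tau_q$ to $a$ and
$\sigma_q$ to $0$, then this lift comes locally from the solution
\begin{equation}\label{alpha.equ}
\alpha_q:\cG_q\ra\langle\tilde a\rangle\times U,\qquad\tau_q\mapsto\tilde a,\quad
\sigma_q\mapsto\gamma_q,
\end{equation}
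where $\gamma_q\in U$ is the Frobenius. If $dc$ vanishes on $A$, then $c$ is a cocycle on
$\langle\tilde a\rangle$, and $\inv_q(\alpha_q^*c)=0$ by (\ref{symbol.equ}).

\begin{lem}\label{four.lem}
There is a set $Q$ of four extra primes and, after moving, an $E$-system on $\Sigma\cup Q$ which lifts
$\phi$, has the given $\alpha_v$ at $\Sigma$ and the solutions {\rm(\ref{alpha.equ})} at $Q$, and whose
functional $\Delta$ factors through $t$.
\end{lem}

\begin{proof}
Choose a set-theoretic section of $E\ra G$ which is compatible with $U$, and let $s:E\ra A$ be the
corresponding coordinate. Then $e=ds$ is inflated from $G$, and lifts of $\phi$ correspond to
$1$-cochains with coboundary $\phi^*e$. Consider the pair $x=(\phi^*e,(\psi_v^*s))$. For
$\kappa\in Z^1(G,A')$ the cochain $-\kappa\cup s$ lies in $\cC(G)$, and
$$\langle\kappa,x\rangle=\Delta_\phi(-\kappa\cup s)=0.$$
Apply Lemma \ref{cheb.lem} with $\cN=\phi^{-1}(U)$ and $P=Z^1(\cG_\Sigma,A')$, then Chebotarev's
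theorem, and then Lemma \ref{PT.lem}. We get an extra prime $q_0$ and a lift
$\psi:\cG_{\Sigma\cup\{q_0\}}\ra E$ with $\psi(\tau_{q_0})=a$. After moving,
$\psi|_{\cG_v}=\psi_v$ for $v\in\Sigma$.

For $c\in\cC(E)$ with $dc$ vanishing on $A$, let $\delta(dc)$ be the invariant of $\psi^*dc$ with
respect to the cochains $\alpha_v^*c$ at $v\in\Sigma$ and $0$ at $q_0$. It vanishes for $c\in\cC(G)$,
as the $G$-system is unobstructed. For $c\in C^2(E,\mu)$ it equals
$\omega_c(\psi(\tau_{q_0}),\psi(\sigma_{q_0}))$, by (\ref{I.equ}) and (\ref{symbol.equ}). So $\delta$
is a well defined functional on a subgroup of $W$. We extend it to $W$, and it satisfies
(\ref{delta.equ}) with $Q_0=\{q_0\}$.

Let $b$ and $Q_1$ be given by Proposition \ref{three.prop}, and put $Q=Q_0\cup Q_1$. The lift $b\psi$
is surjective, since it is ramified at $Q$. With the solutions (\ref{alpha.equ}) it forms an
$E$-system. If $dc$ vanishes on $A$, then
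$$\Delta_{b\psi}(c)=\delta(dc)+\rho_b(dc)-\sum_{q\in Q}\inv_q(\alpha_q^*c)=0.$$
Any $c$ with $t(c)=0$ differs from such a cochain by an element of $C^2(E,\mu)$, which is killed by
$\Delta_{b\psi}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step.prop} when $|A|=2$]
Here $\cT=\mZ/2$, and $t(c)=dc(a,a,a)$. So the functional $\Delta$ of Lemma \ref{four.lem} is either
$0$ or $t$. In the second case, choose one $q\in Q$ and replace $\alpha_q$ by the solution
$\tau_q\mapsto\tilde a$, $\sigma_q\mapsto\tilde a^2\gamma_q$, which has the same image in $E$. Apply
(\ref{symbol.equ}) to the difference of the two pullbacks of $c$. It shows that $\Delta(c)$ changes,
up to sign, by
$$c(\tilde a,\tilde a^2)-c(\tilde a^2,\tilde a)=dc(\tilde a,\tilde a,\tilde a)=t(c).$$
The new system is therefore unobstructed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step.prop} when $|A|>2$]
Let $X$ be the set of functionals on $\cT$. Apply Lemma \ref{four.lem} once for each $i\in X$, each
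time adding the primes found so far to $\Sigma$ with unramified local solutions. We get lifts $\psi_i$
which are ramified outside $\Sigma$ exactly at disjoint sets $Q_i$ of four primes. Regard each as an
$E$-system on $\Sigma'=\Sigma\cup\bigcup_iQ_i$, with unramified local solutions at $Q_j$ for
$j\neq i$. Then $\Delta_{\psi_i}=w_i\circ t$ for some $w_i\in X$.

Let $G'$ be the fiber product over $G$ of copies of $E$ indexed by $X$, and let $A_i\subseteq G'$ be
the $i$-th copy of $A$. As the sets $Q_i$ are disjoint, $\phi'=(\psi_i)_i:\cG_{\Sigma'}\ra G'$ is onto.
Put $E'=A\rtimes G'$, and define $m_i,\pr_i:E'\ra E$ by $m_i(x,g)=xg_i$ and $\pr_i(x,g)=g_i$. For
$c\in\cC(E)$ put
$$\zeta_i(c)=m_i^*dc-\pr_i^*dc\in Z^3(E',\mu).$$
This cocycle vanishes on $G'$, and restricts to $dc|_A$ on $A$.

Let $\pi_i:H^3(E',\mu)\ra H^3(A\times A_i,\mu)$ be the restriction, followed by the projection onto the
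classes which vanish on both factors. It kills the classes inflated from $G'$. It sends $\zeta_i(c)$ to
$\crs(t(c))$, and $\zeta_j(c)$ to $0$ for $j\neq i$. By Lemma \ref{cross.lem}, there is therefore a
functional $\varepsilon=\sum_i\varepsilon_i\circ\pi_i$ on $H^3(E',\mu)$ such that
\begin{equation}\label{eps.equ}
\varepsilon(\zeta_i(c))=-(w_i+i)(t(c))\qquad\text{for all }i\in X,\ c\in\cC(E).
\end{equation}

Apply Proposition \ref{three.prop} to $E'\ra G'$, the set $\Sigma'$ and the lift $(0,\phi')$, with
$Q_0=\emptyset$ and $\delta=-\varepsilon$. We obtain a cocycle $b$, trivial on $\Sigma'$ and ramified at
a set $Q'$ of three extra primes for $\phi'$, such that $b(\tau_q)=a$ and $b(\sigma_q)=0$ for $q\in Q'$,
and
\begin{equation}\label{J.equ}
J((b,\phi')^*\zeta)=\varepsilon(\zeta)
\end{equation}
for all $\zeta\in Z^3(E',\mu)$ which vanish on $A$ and on $G'$.

Each $b\psi_i=m_i\circ(b,\phi')$ is an $E$-system on $\Sigma'\cup Q'$, with the local solutions of
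$\psi_i$ at $\Sigma'$ and the solutions (\ref{alpha.equ}) at $Q'$. The difference
$$D_i(c)=\Delta_{b\psi_i}(c)-\Delta_{\psi_i}(c)$$
is the invariant of $(b,\phi')^*\zeta_i(c)$ with respect to the cochains $0$ at $\Sigma'$ and
$\alpha_q^*c$ at $q\in Q'$. These cochains do not depend on $i$. So (\ref{J.equ}), applied to
$\zeta_i(c)-\zeta_j(c)$, shows that
$$D(c):=D_i(c)-\varepsilon(\zeta_i(c))$$
is independent of $i$. If $dc$ vanishes on $A$, then (\ref{J.equ}) applies to $\zeta_i(c)$ itself, and
$D(c)=0$. Also $D$ kills $C^2(E,\mu)$. Hence $D=w\circ t$ for some $w\in X$, and (\ref{eps.equ}) gives
$$\Delta_{b\psi_i}=\big(w_i-(w_i+i)+w\big)\circ t=(w-i)\circ t\qquad\text{for all }i\in X.$$
For $i=w$ the system $b\psi_i$ is unobstructed. Its local solutions outside $\Sigma$ are unramified
except at the seven primes of $Q_i\cup Q'$, where they are given by (\ref{alpha.equ}). Dropping the other
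primes gives the required system.
\end{proof}

\end{document}
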